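# Uniqueness in law for stochastic heat and Volterra equations without Hölder continuity or ellipticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove uniqueness in law for the one-dimensional stochastic heat equation with space-time white noise when the noise coefficient is a positive continuous function times a unimodal function, which may vanish. No modulus of continuity in the solution variable is needed. This gives a Stroock–Varadhan theorem for the equation. It also settles uniqueness in law for nonnegative solutions with coefficient $u^\gamma$, $0<\gamma<1/2$, and for super-Brownian motion with a density-dependent branching rate. The method applies to scalar fractional Volterra equations as well. The proof is a verification argument, followed by a scaling argument showing that the resulting upper and lower bounds coincide.

## 1. Results

On a time interval $[0,T]$ we consider two equations for a real-valued unknown $u$. The first is the stochastic heat equation
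$$\partial_tu=\tfrac12\partial_x^2u+\psi(t,x)+\sigma(t,x,u)\dot W,\qquad u(0,\cdot)=u_0, \tag{H}$$
on $S=\mathbb R$ or on a circle $S=\mathbb T$ of length at least $1$. Here $\dot W$ is space-time white noise. The second is the Volterra equation
$$u(t)=u_0+\int_0^tK(t-s)\psi(s)\,ds+\int_0^tK(t-s)\sigma(u(s))\,dW_s, \tag{V}$$
where $K(t)=t^{\alpha-1}/\Gamma(\alpha)$ and $\frac12<\alpha\le1$. The *data* $u_0,\psi$ are deterministic, bounded and continuous.

For (V), let $S=\{0\}$ with unit mass. With $z=(t,x)\in[0,T]\times S$, both equations have the form
$$u(z)=m(z)+\int G(z,w)\,\sigma(w,u(w))\,W(dw), \tag{1}$$
where
$$m(z)=m[u_0,\psi](z)=P_tu_0(x)+\int G(z,w)\psi(w)\,dw.$$
The kernel $G(z,w)$ is the heat kernel or $K$, and vanishes unless $w$ is earlier than $z$. The operator $P_t$ is the heat semigroup or the identity.

A *solution* is a predictable field, on some filtered probability space carrying $W$, that satisfies (1) almost surely for each $z$ and has $\sup_z\mathbb E\,u(z)^2<\infty$. For coefficients of linear growth, stopping and Gronwall's lemma show that the usual continuous $C_{\rm tem}$-valued solutions satisfy this moment condition.

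Call $\varphi:\mathbb R\to[0,1]$ a *profile* if, for some $y_0$, it equals $1$ near $y_0$, is nondecreasing on $(-\infty,y_0]$, and is nonincreasing on $[y_0,\infty)$. A profile need not be continuous.

**Theorem 1.** Let
$$\sigma(z,y)=g(z,y)\varphi(y)\le\Lambda(1+|y|),$$
where $\varphi$ is a profile and $g$ is continuous and strictly positive. For (H), assume that $g$ is locally Lipschitz in $z$, locally uniformly in $y$. For (V), assume that $g$ does not depend on $z$. Then any two solutions have the same law.

The conclusion also holds if $\psi$ is replaced by $\psi+b(z,u)$, where $b=\sigma\beta$, $|b|\le\Lambda(1+|y|)$, and $\beta$ is measurable and locally bounded. If $S=\mathbb R$, we require $\beta$ to vanish for $x$ outside a compact set.

**Corollary 2.** Uniqueness in law holds in the following cases.

- **(a)** Equations (H) and (V), when $\sigma=\sigma(y)$ is continuous, nowhere zero and of linear growth. On the circle, and for (V), any measurable drift of linear growth may be added.
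- **(b)** Nonnegative solutions of (H) with $\sigma=y^\gamma$, for every $0<\gamma\le1$.
- **(c)** Nonnegative solutions of (H) with $\sigma=\sqrt{a(x,y)\,y}$. Here $a$ is bounded, positive and continuous on $S\times[0,\infty)$, and locally Lipschitz in $x$, locally uniformly in $y$.
- **(d)** Nonnegative solutions of the rough CEV equation, for every $0<\gamma\le1$ and $c_2>0$:
$$u(t)=u_0+\int_0^tK(t-s)\big[(c_0-c_1u(s))\,ds+c_2u(s)^\gamma\,dW_s\big].$$

*Proof.* In (a), take $\varphi=1$, changing the sign of $W$ if necessary. In the other cases take $\varphi=\min(1,y_+^\gamma)$ and $y_0=2$, with $\gamma=\frac12$ in (c), and put the factor $\max(1,y_+^\gamma)$ into $g$. In (d), $\beta$ is a multiple of $y_+^{1-\gamma}$. ∎

Weak existence for continuous coefficients is classical; see [Sh, MP, ALP].

### Previous results and what is new

**General coefficients.** Pathwise uniqueness for (H) holds for Hölder exponents $\gamma>3/4$ (Mytnik–Perkins [MP]) and $\gamma=3/4$ (Li–Xiong–Yang [LXY]). For signed solutions with $\sigma=|y|^\gamma$ and $\gamma<3/4$, uniqueness in law fails (Mueller–Mytnik–Perkins [MMP]). Thus unimodality cannot simply be dropped from Theorem 1.

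**Nondegenerate coefficients.** Bass and Perkins [BP] proved uniqueness in law for a class of coefficients that excludes pointwise dependence on $u$. For pointwise coefficients, Han proved it for Hölder exponents above $3/4$ [Han1], then above $2/3$ [Han2], and recently for every positive exponent [Han3]. Part (a) needs only continuity, as in the Stroock–Varadhan theorem for SDEs.

**Nonnegative solutions.** Duality gives uniqueness in law for $\sigma=\sqrt y$, for $y^\gamma$ with $\frac12<\gamma<1$ (Mytnik [My]), and for Wright–Fisher and certain other analytic variances (Athreya–Tribe [AT]). To my knowledge, (b) was open for $\gamma<\frac12$. For the equation in (c), [MMP, Introduction] records that "any kind of uniqueness" is unresolved unless $a$ is constant, even for smooth $a$. Pathwise uniqueness is false for $\gamma<\frac12$ with immigration [BMP], and for $\gamma=\frac12$ [LS].

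**Volterra equations.** Pathwise uniqueness is known when $\alpha\gamma>\frac12$ [MS], and uniqueness in law is known in the affine case [ALP]. Hamaguchi [Ham] proved uniqueness in law for nondegenerate coefficients under the balance condition $\alpha\gamma>\frac12$, and suggested that it might be weakened or dropped. Part (a) removes it for (V). Part (d) includes coefficients for which pathwise uniqueness was recently disproved [Hu, Ne, KC].

Our theorem concerns scalar equations only. The papers [Han2, Ham] also treat systems.

### Method and credit

Aichinger and Desmettre [AD] solve a non-Markovian control problem by verification. They undo the convolution with the resolvent of the first kind and move first-order terms into the drift. Every competitor then differs from their candidate by a remainder with a sign.

Our uniqueness proof has a similar structure. After localization, an arbitrary weak solution is a competitor in the problem of optimizing $\mathbb EF(u)$ over all random coefficients lying between two Lipschitz envelopes of $\sigma$. For suitable $F$, the envelopes themselves are optimal (Sections 3–4). A small rescaling pushes the upper envelope below the lower one while hardly moving the solution. The two optimal values therefore merge (Sections 5–6).

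Several ingredients are known. The sign of the remainder comes from the convexity argument of Cox–Fleischmann–Greven [CFG]; see [JKM, CK, JP] for related comparisons between equations with deterministic coefficients. Comparison with a random coefficient in one dimension goes back to [Haj, EJS]. Our discretization is close to Alfonsi's [Al]. Combining comparison with scaling is familiar from nonlinear diffusion [BC].

## 2. Equations with random Lipschitz coefficients

Put $H=\frac14$ for (H) and $H=\alpha-\frac12$ for (V).

A *control* is a possibly random function $\rho(w,y)$ that is predictable for each $y$, is Lipschitz in $y$ with a deterministic constant, and satisfies $0\le\rho\le\Lambda(1+|y|)$.

Picard iteration gives a unique solution $u^\rho$ of (1) with $\rho$ in place of $\sigma$. If $\rho$ is deterministic, the law of $u^\rho$ does not depend on the probability space. On the circle, it is then a Markov process in $C(\mathbb T)$.

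For $N=u^\rho-m$ and $p\ge2$, the Burkholder and Gronwall inequalities give the standard bounds
$$\|N(z)\|_p\le C,\qquad \|N(z)-N(z')\|_p\le C\big(|t-t'|^H+|x-x'|^{1/2}\big). \tag{2}$$
The constant depends on $p,T,\alpha,\Lambda$ and the sup norms of the data. **It does not depend on the Lipschitz constant of $\rho$**, nor on the length of the circle. If $\rho\le B$, it can be chosen to depend only on $p,T,\alpha,B$.

By Kolmogorov's criterion, $u^\rho$ has a continuous version. Its supremum over $[0,T]\times I$ is bounded in $L^p$, uniformly over intervals $I$ of length at most one.

Every solution $u$ of (1) equals $u^{\rho_u}$ for the control
$$\rho_u(w,y)=\min\{\sigma(w,u(w)),\,\Lambda(1+|y|)\}.$$
So these bounds hold for all solutions.

## 3. A discrete resolvent

Partition space-time into cells $Q=(k\delta,(k+1)\delta]\times I$, and call $k\ge0$ the *layer* of $Q$. Coefficients and $\psi$ are extended past $T$ by their values at $T$. We define a constant $c_\delta$ and a nonnegative matrix $A(Q,Q')$ with row sums at most $1$. Each row is supported on finitely many cells in earlier layers.

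**Heat equation.** The intervals $I$ have length $h$, with $\delta=h^2/2$ and $c_\delta=1/h$. On a circle, $h$ divides the length. For $k\ge1$, the row $A(Q,\cdot)$ gives weights $\frac14,\frac12,\frac14$ to the cells of layer $k-1$ over $I-h,I,I+h$. Rows in layer $0$ vanish.

**Volterra equation.** Take $I=S$, $c_\delta=K(\delta)$ and $r_j=(j+1)^{\alpha-1}$. Define $\theta_j$ by $r_j=\sum_{i=1}^j\theta_ir_{j-i}$ for $j\ge1$. Let $A(Q,Q')=\theta_j$ when $Q'$ lies $j$ layers before $Q$.

The ratios $r_{j+1}/r_j$ are nondecreasing, $\theta_1=r_1>0$, and
$$\theta_{j+1}r_j=\sum_{i=1}^j\theta_i\,(r_{j+1}r_{j-i}-r_jr_{j+1-i}).$$
Hence $\theta_j\ge0$ by induction; this is Kaluza's argument. Since $r_j$ is nonincreasing, the defining relation also gives $\sum_{i\le j}\theta_i\le1$.

In both cases put $\mathcal G=\sum_{j\ge0}A^j$. Its inverse $\mathrm{Id}-A$ is a discrete version of the heat operator, or of the derivative of the resolvent of the first kind of $K$. Let $Q_z$ be the cell containing $z$, and let $x_Q$ be the spatial centre of $Q$. Define
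$$G^\delta(z,w)=c_\delta\,\mathcal G(Q_z,Q_w)\,\mathbf 1_{\{w\text{ earlier than }z\}},$$
$$\mu(Q)=\Big(1-\sum_{Q'}A(Q,Q')\Big)u_0(x_Q)+c_\delta\int_Q\psi,\qquad m^\delta(z)=(\mathcal G\mu)(Q_z).$$
Along a sequence $\delta\to0$,
$$\int_SG^\delta(z,(s,\xi))^2\,d\xi\le C(t-s)^{2H-1},\qquad \sup_z\|G^\delta(z,\cdot)-G(z,\cdot)\|_{L^2}\to0. \tag{3}$$
For (V), this follows from $K(t-s+2\delta)\le G^\delta\le K(t-s)$. For (H), the local central limit theorem gives $G^\delta\le C(t-s)^{-1/2}$, and uniform convergence on $t-s\ge\varepsilon$ for each $\varepsilon>0$. Both kernels have spatial integral $1$, which gives (3).

Moreover, $m^\delta\to m$ boundedly and pointwise for $t>0$. For (H), use the central limit theorem. For (V), use (3) and $\mathcal G(\mathbf 1-A\mathbf 1)=\mathbf 1$.

Given a control $\rho$, construct one process $Y^Q$ on the time interval of each cell, layer by layer:
$$Y^Q_{\rm in}=\mu(Q)+\sum_{Q'}A(Q,Q')Y^{Q'}_{\rm out},\qquad dY^Q_t=c_\delta\int_I\rho(t,x,Y^Q_t)\,W(dt,dx). \tag{4}$$
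The subscripts denote initial and final values. Set $u^\delta(t,x)=Y^Q_t$ on $Q$.

**Lemma 3.** For $t>0$, both $u^\delta(z)$ and $Y^{Q_z}_{\rm out}$ converge to $u^\rho(z)$ in $L^2$. The first bound in (2), with $p=2$, holds for $u^\delta-m^\delta$ uniformly in $\delta$.

*Proof.* By (4), $Y_{\rm out}=\mathcal G(\mu+Y_{\rm out}-Y_{\rm in})$. Therefore
$$u^\delta(z)=m^\delta(z)+\int G^\delta(z,w)\rho(w,u^\delta(w))\,W(dw).$$
The moment bound follows from (3) and Gronwall's lemma. The functions $e_\delta=\mathbb E|u^\delta-u^\rho|^2$ are thus uniformly bounded, and
$$e_\delta(z)\le3|m^\delta(z)-m(z)|^2+o(1)+C_\rho\int G(z,w)^2e_\delta(w)\,dw.$$
By the reverse Fatou lemma, $e=\limsup e_\delta$ satisfies $e\le C_\rho\int G^2e$. Hence $e=0$. Finally, $\|Y^{Q_z}_{\rm out}-u^\delta(z)\|_2\le Cc_\delta|Q_z|^{1/2}\to0$. ∎

The next estimates do not involve Lipschitz constants.

**Lemma 4.** Let $u,\tilde u$ be solutions with controls $\rho,\tilde\rho$ and data $(u_0,\psi)$, $(\tilde u_0,\tilde\psi)$, on one filtered space.

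(i) If the controls and the noises are the same, then
$$\mathbb E|u(z)-\tilde u(z)|\le m\big[\,|u_0-\tilde u_0|,\,|\psi-\tilde\psi|\,\big](z).$$

(ii) For (H), suppose that the controls, noises and data agree over $[x-\ell,x+\ell]$. Either solution may live on a circle of length greater than $2\ell$, extended periodically. Then
$$\mathbb E|u(t,x)-\tilde u(t,x)|\le Ce^{-\ell^2/(4t)}.$$
Here $C$ depends only on $T,\Lambda$ and the sup norms of the data. If the controls are bounded by $B$ and the data agree everywhere, it depends only on $T,B$.

*Proof.* Discretize both solutions on the same grid, and put $D(Q)=\mathbb E|Y^Q_{\rm out}-\tilde Y^Q_{\rm out}|$.

Consider a cell on which the controls and noises agree. There $d(Y-\tilde Y)=(Y-\tilde Y)\,dM$ for a continuous martingale $M$ with bounded bracket. Hence $|Y-\tilde Y|$ is a martingale, and throughout this cell
$$\mathbb E|u^\delta-\tilde u^\delta|=D(Q)\le|\mu-\tilde\mu|(Q)+(AD)(Q).$$

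In (i), this gives $D\le\mathcal G|\mu-\tilde\mu|$. Since $\mu$ is a positive linear function of the data, the claim follows as $\delta\to0$.

In (ii), we have $D\le AD$ on the cells over $[x-\ell,x+\ell]$. Iterating bounds $D(Q_z)$ by $\sup D$ times the probability that the walk with transition matrix $A$ moves at least $\ell-h$ within $t/\delta$ steps. By the maximal Azuma inequality, this probability is at most $2e^{-(\ell-h)^2/(4t)}$. Lemma 3 bounds $\sup D$ as required, since $m^\delta=\tilde m^\delta$ when the data agree everywhere. Let $\delta\to0$. ∎

## 4. Verification

Let $\mathcal D$ be the class of continuous functions $F:\mathbb R^d\to\mathbb R$, for any $d$, that have at most quadratic growth and satisfy
$$F(y+v+v')-F(y+v)-F(y+v')+F(y)\ge0\qquad\text{for }v,v'\in[0,\infty)^d.$$
These are the *directionally convex* functions. For $F\in C^2$, the inequality means that $\partial_i\partial_jF\ge0$ for all $i,j$. The class is preserved by mollification and by composition with affine maps whose matrices have nonnegative entries.

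**Lemma 5.** Let $s_1,\dots,s_d:[t_0,t_1]\times\mathbb R\to[0,\infty)$ be bounded and Lipschitz. Let $\mathcal T$ be the transition operator, from $t_0$ to $t_1$, of the independent diffusions $d\xi^i=s_i(t,\xi^i)\,dB^i$. If $F\in\mathcal D$, then $\mathcal TF\in\mathcal D$.

Moreover, let $Z$ be a continuous martingale with moments of all orders and $d\langle Z^i,Z^j\rangle=\mathbf 1_{i=j}\,\nu_i\,dt$, where the $\nu_i$ are bounded. If $\nu_i\le s_i(t,Z^i_t)^2$ for all $i$, then
$$\mathbb EF(Z_{t_1})\le\mathbb E\,\mathcal TF(Z_{t_0}).$$
If $\nu_i\ge s_i(t,Z^i_t)^2$ for all $i$, the reverse inequality holds.

*Proof.* First suppose that the $s_i$ are smooth with bounded derivatives, and that $F$ is smooth with derivatives of polynomial growth. Put $a_i=s_i(t,y_i)^2$ and $V(t,y)=\mathbb EF(\xi^{t,y}_{t_1})$. Then $V$ is smooth, its derivatives have polynomial growth, and $\partial_tV+\frac12\sum_ka_k\partial_k^2V=0$.

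Since $a_k$ depends only on $(t,y_k)$, each $V_{ij}=\partial_i\partial_jV$ satisfies a closed equation:
$$\Big(\partial_t+\tfrac12\sum_ka_k\partial_k^2+\tfrac12a_i'\partial_i+\tfrac12a_j'\partial_j+\tfrac12\mathbf 1_{i=j}\,a_i''\Big)V_{ij}=0.$$
Absorb the first-order terms into the drift of a diffusion $\hat\xi$ started at $(t,y)$. The Feynman–Kac formula gives
$$V_{ij}(t,y)=\mathbb E\Big[\partial_i\partial_jF(\hat\xi_{t_1})\exp\Big(\tfrac12\mathbf 1_{i=j}\int_t^{t_1}a_i''(r,\hat\xi^i_r)\,dr\Big)\Big]\ge0.$$
Thus $\mathcal TF\in\mathcal D$. By Itô's formula,
$$\mathbb EF(Z_{t_1})-\mathbb E\,\mathcal TF(Z_{t_0})=\tfrac12\sum_i\mathbb E\int_{t_0}^{t_1}V_{ii}(t,Z_t)\big(\nu_i-a_i(t,Z^i_t)\big)\,dt.$$
This remainder has the asserted sign.

In general, mollify $F$ and approximate each $s_i$ uniformly by smooth nonnegative functions. Approximate from above for the first inequality and from below for the second. Sufficiently fine mollifications of $s_i+\varepsilon$ and $(s_i-\varepsilon)_+$ do this. The diffusions converge in $L^2$ because $s_i$ is Lipschitz, so all assertions pass to the limit. ∎

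Fix points $z_1,\dots,z_d$ with positive times, and abbreviate $F(u(z_1),\dots,u(z_d))$ to $F(u)$.

**Proposition 6.** Let $s(z,y)\ge0$ be deterministic, bounded and jointly Lipschitz. Let $\rho$ be a bounded control, and let $F\in\mathcal D$. Use the same data for $u^\rho$ and $u^s$.

If $\rho\le s$, then $\mathbb EF(u^\rho)\le\mathbb EF(u^s)$. If $\rho\ge s$, the reverse inequality holds.

*Proof.* By Lemma 3, it suffices to prove this for the final values in the cells $Q_{z_i}$ of the scheme (4). Keep only the finitely many cells $Q$ with $\mathcal G(Q_{z_i},Q)>0$ for some $i$.

Let $X_k$ be the vector of final values of these cells in layers before $k$. For a large enough $k_*$, the quantity of interest is $\mathbb EF_{k_*}(X_{k_*})$ with $F_{k_*}\in\mathcal D$.

During layer $k$, let $Z_t$ consist of the constant vector $X_k$ and the processes $Y^Q_t$ of that layer. It is a martingale with orthogonal components, and it ends at $X_{k+1}$. By (4), it starts at $\mathcal A_k(X_k)$, where $\mathcal A_k$ is affine with a nonnegative matrix.

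Let $\mathcal T_k$ be the operator of Lemma 5 with coefficient $0$ for the constant coordinates, and with coefficient
$$s_Q(t,y)=c_\delta\Big(\int_Is(t,x,y)^2\,dx\Big)^{1/2}$$
for $Y^Q$. Define backwards $F_k=(\mathcal T_kF_{k+1})\circ\mathcal A_k$. These functions belong to $\mathcal D$ and do not depend on $\rho$, and $F_0$ is a constant.

If $\rho\le s$, Lemma 5 gives $\mathbb EF_{k+1}(X_{k+1})\le\mathbb EF_k(X_k)$. The inequality is reversed if $\rho\ge s$, so it is an equality if $\rho=s$. Iterating proves the claim. ∎

**Corollary 7.** Let $s^-\le\rho\le s^+$, with $s^\pm$ as in Proposition 6. Put $v^\pm=u^{s^\pm}$ and
$$\Delta(z,z')=\mathbb E[v^+(z)v^+(z')]-\mathbb E[v^-(z)v^-(z')].$$
Then $\Delta\ge0$. If $F\in C^2$ and $|\partial_i\partial_jF|\le M$ for all $i,j$, then
$$|\mathbb EF(u^\rho)-\mathbb EF(v^-)|\le\frac M2\sum_{i,j}\Delta(z_i,z_j). \tag{5}$$

*Proof.* The function $y_1y_2$ belongs to $\mathcal D$, so $\Delta\ge0$. Put $F_*(y)=\frac M2(\sum_iy_i)^2$. Then $F_*$ and $F_*\pm F$ belong to $\mathcal D$. Proposition 6 gives
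$$|\mathbb EF(u^\rho)-\mathbb EF(v^-)|\le\mathbb EF_*(u^\rho)-\mathbb EF_*(v^-)\le\mathbb EF_*(v^+)-\mathbb EF_*(v^-).\qquad∎$$

## 5. Closing the gap by scaling

Let $[y]_R$ denote the projection of $y$ onto $[-R,R]$. In this section and the next we assume the following bounded version of our hypotheses.

**(B)** We have $\sigma=g\varphi$, where $\varphi$ is a profile with $y_0=0$. The function $\log g$ is bounded, uniformly continuous, and $\kappa$-Lipschitz in $z$ for the distance $|t-t'|+|x-x'|$. For some $R$, $g(z,y)=g(z,[y]_R)$.

Put $B=\sup\sigma$, and define the Lipschitz envelopes
$$\sigma_n^-(z,y)=\inf_{y'}\{\sigma(z,y')+n|y-y'|\},\qquad \sigma_n^+(z,y)=\sup_{y'}\{\sigma(z,y')-n|y-y'|\}.$$
They are jointly Lipschitz, and
$$\inf_{|y'-y|\le B/n}\sigma(z,y')\le\sigma_n^-(z,y)\le\sigma(z,y)\le\sigma_n^+(z,y)\le\sup_{|y'-y|\le B/n}\sigma(z,y'). \tag{6}$$
Let $v_n^\pm$ be the corresponding solutions, and let $\Delta_n$ be their gap as in Corollary 7.

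For $0<\lambda<1$, put $D_\lambda(t,x)=(\lambda t,\sqrt\lambda\,x)$.

**Proposition 8.** Consider (V), or (H) on $\mathbb R$. Assume (B) and
$$g(D_\lambda z,y)\le\lambda^{-H/2}g(z,y)\qquad\text{for all }z,y\text{ and }0<\lambda<1. \tag{7}$$
Then $\Delta_n(z,z')\to0$ for all $z,z'$.

Condition (7) is automatic when $g$ does not depend on $z$.

*Proof.* Fix $\lambda<1$. For $q\in(\lambda,1)$, put $\tilde v_n(z)=q\,v_n^+(D_\lambda z)$. By scaling, $\tilde v_n$ solves (1) for a rescaled white noise, with coefficient
$$\tilde s_n(z,y)=q\lambda^H\sigma_n^+(D_\lambda z,y/q).$$
Its data are $\tilde u_0=q\,u_0(\sqrt\lambda\,\cdot)$ and $\tilde\psi=q\lambda^\vartheta\psi\circ D_\lambda$, where $\vartheta=1$ for (H) and $\vartheta=\alpha$ for (V).

We claim that $q=q(\lambda)$ can be chosen so that
$$\tilde s_n\le\sigma_n^-\qquad\text{for all large }n. \tag{8}$$
By (6) and (7), it suffices to show that $\lambda^{H/2}\sigma(z,y')\le\sigma(z,y'')$ whenever $|y'-y/q|\le B/n$ and $|y''-y|\le B/n$. We treat the two factors of $\sigma$ separately.

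For $g$, note that $|[y']_R-[y'']_R|\le R(1-q)+2B/n$. Uniform continuity of $\log g$ gives $\lambda^{H/2}g(z,y')\le g(z,y'')$ if $q$ is close enough to $1$ and $n$ is large. Fix such a $q$.

For $\varphi$, choose $\eta>0$ with $\varphi=1$ on $[-2\eta,2\eta]$. Take $n$ so large that $B/n\le\eta$ and $2B/n\le(1/q-1)\eta$. If $|y|\le\eta$, then $\varphi(y'')=1$. Otherwise $y''$ lies between $0$ and $y'$. In both cases $\varphi(y')\le\varphi(y'')$. This proves (8).

Let $\bar v_n$ solve the equation with coefficient $\tilde s_n$, the rescaled noise, and the *original* data. By (8) and Proposition 6, for large $n$,
$$\mathbb E[\bar v_n(z)\bar v_n(z')]\le\mathbb E[v_n^-(z)v_n^-(z')]. \tag{9}$$
By Lemma 4(i),
$$\mathbb E|\bar v_n(z)-v_n^+(z)|\le m\big[\,|u_0-\tilde u_0|,|\psi-\tilde\psi|\,\big](z)+\mathbb E|q\,v_n^+(D_\lambda z)-v_n^+(z)|.$$
As $\lambda\uparrow1$, both terms tend to zero uniformly in $n$. For the first, use dominated convergence. For the second, use (2) and the continuity of $m$.

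The uniform $L^4$ bounds and the inequality $\|X\|_2\le\|X\|_1^{1/3}\|X\|_4^{2/3}$ give the same convergence in $L^2$. Hence (9) bounds $\limsup_n\Delta_n(z,z')$ by a quantity that tends to zero as $\lambda\uparrow1$. Since $\Delta_n\ge0$, the result follows. ∎

## 6. The circle and inhomogeneous coefficients

Scaling is not available globally on a circle, and (7) may fail. Both are available locally, with an exponentially small error over short times.

**Proposition 9.** For (H) on a circle, (B) implies $\Delta_n(z,z')\to0$ for all $z,z'$.

*Proof.* Fix $\ell>0$ with $6\ell<|\mathbb T|$ and $8\kappa\ell\le H$.

In Steps 1 and 2, start $v_n^\pm$ from $f\in C(\mathbb T)$ at time $r$, and observe them at time $r+\tau\le T$, where $\tau\le\ell$. They have the same mean $m$, so $\Delta_n$ is a difference of covariances. Constants in these steps do not depend on $n,r,\tau,f$.

**Step 1: the covariance gap.** We show that, for some $c>0$ and all $x,x'$,
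$$\limsup_n\Delta_n\big((r+\tau,x),(r+\tau,x')\big)\le Ce^{-c/\tau}. \tag{10}$$

Suppose first that $\operatorname{dist}(x,x')\le2\ell$. Translate $(r,x)$ to the origin. On $[0,\tau]\times\mathbb R$, consider the equation with the periodically extended data and with $g$ replaced by
$$g^\circ(t,\xi,y)=g(t,[\xi]_{3\ell},y).$$
It satisfies (B). It also satisfies (7), because
$$\log\frac{g^\circ(D_\lambda z,y)}{g^\circ(z,y)}\le\kappa(1-\lambda)(\tau+3\ell)\le\frac H2\log\frac1\lambda.$$
Its covariance gap therefore tends to zero by Proposition 8.

Drive this equation by a noise that agrees with the circle noise over $[-3\ell,3\ell]$. By Lemma 4(ii), its envelope solutions are within $Ce^{-\ell^2/(4\tau)}$ in $L^1$ of those on the circle, at both $x$ and $x'$. The centred solutions are uniformly bounded in $L^4$. By interpolation, the covariances differ by at most $Ce^{-c/\tau}$. This proves (10) in this case.

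Now suppose that $\operatorname{dist}(x,x')>2\ell$. Set the coefficient $\sigma_n^\pm$ to zero outside $[x-\ell,x+\ell]$. By the same estimates, this changes the solution at $x$ by at most $Ce^{-c/\tau}$ in $L^2$. Do the same separately for $x'$. The two modified solutions use disjoint parts of the noise, so they are independent. Thus both covariances in $\Delta_n$ are $O(e^{-c/\tau})$.

**Step 2: one time step.** Let $\mathcal L$ be the class of functions on $C(\mathbb T)$ that are $1$-Lipschitz for the $L^1(\mathbb T)$ norm. They extend to $L^1(\mathbb T)$.

Let $\mathcal P^\pm_{r,t}$ be the transition operators for $\sigma_n^\pm$. By Lemma 4(i), they preserve $\mathcal L$. Put
$$d_n(r,\tau,f)=\sup_{\Phi\in\mathcal L}\big|\mathcal P^+_{r,r+\tau}\Phi(f)-\mathcal P^-_{r,r+\tau}\Phi(f)\big|.$$
These functions are $2$-Lipschitz in $f$, and are uniformly bounded by (2). We claim that
$$\limsup_nd_n(r,\tau,f)\le C\tau^2. \tag{11}$$

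Divide the circle into $d$ equal arcs $I_i$, with centres $x_i$. Suppress the time $r+\tau$ from the notation. For $\Phi\in\mathcal L$, set
$$F(y)=\Phi\Big(m+\sum_i\big(y_i-m(x_i)\big)\mathbf 1_{I_i}\Big).$$
By (2), replacing $\Phi(v_n^\pm)$ with $F(v_n^\pm(x_1),\dots,v_n^\pm(x_d))$ changes the expectation by at most $Cd^{-1/2}$.

The function $F$ is $C/d$-Lipschitz in each coordinate. Let $F_\varepsilon$ be its convolution with the centred Gaussian of covariance $\varepsilon^2\mathrm{Id}$. Then
$$|F_\varepsilon-F|\le C\varepsilon,\qquad|\partial_i\partial_jF_\varepsilon|\le\frac C{d\varepsilon}.$$
These bounds are uniform in $\Phi$. Apply (5) with $\rho=\sigma_n^+$, and then (10), to get
$$\limsup_nd_n(r,\tau,f)\le C\big(d^{-1/2}+\varepsilon+d\,\varepsilon^{-1}e^{-c/\tau}\big).$$
Taking $d=\lceil\tau^{-4}\rceil$ and $\varepsilon=\tau^2$ proves (11).

**Step 3: summing the errors.** Return to the solutions started from $u_0$ at time $0$. Fix $t>0$, and put $\tau=t/k\le\ell$ and $t_j=j\tau$. We have
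$$\mathcal P^+_{0,t}-\mathcal P^-_{0,t}=\sum_{j=0}^{k-1}\mathcal P^-_{0,t_j}\big(\mathcal P^+_{t_j,t_{j+1}}-\mathcal P^-_{t_j,t_{j+1}}\big)\mathcal P^+_{t_{j+1},t}.$$
Consequently, for $\Phi\in\mathcal L$,
$$\big|\mathbb E\Phi(v_n^+(t))-\mathbb E\Phi(v_n^-(t))\big|\le\sum_{j=0}^{k-1}\mathbb E\,d_n\big(t_j,\tau,v_n^-(t_j)\big).$$
By (2), the laws of $v_n^-(t_j)$ are tight in $C(\mathbb T)$. By equicontinuity, (11) holds uniformly on compact sets of $f$. The upper limit of the right side is therefore at most $Ck\tau^2=Ct\tau$. Letting $k\to\infty$ shows that the left side tends to zero.

Bounded members of $\mathcal L$ determine laws on $C(\mathbb T)$. Hence, along any subsequence on which both $v_n^+(t)$ and $v_n^-(t)$ converge in law, the limits agree.

Finally, for $t\le t'$ and $N=v_n^\pm-m$,
$$\mathbb E[N(t,x)N(t',x')]=\mathbb E\big[N(t,x)\,(P_{t'-t}N(t,\cdot))(x')\big].$$
The expression inside the last expectation is a fixed continuous function of $v_n^\pm(t)$. It is uniformly integrable by (2). Tightness and equality of the limits now give $\Delta_n\to0$. ∎

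## 7. Proof of Theorem 1

### The case $b=0$

Subtracting a constant from $u$, assume $y_0=0$. Let $u$ be any solution. Fix points $z_1,\dots,z_d$ with positive times, and a function $F\in C^2$ that is bounded together with its first two derivatives.

**Truncation.** Take $R$ large. On the circle and for (V), let $S_R=S$ and let $\chi$ be the identity.

On the line, let $S_R=[-R,R]$. Let $\chi:\mathbb R\to S_R$ be the $4R$-periodic, $1$-Lipschitz map that is the identity on $S_R$. In this case, pose the truncated equation on the circle $\mathbb R/4R\mathbb Z$, identified with $[-2R,2R)$, and drive it by the restriction of $W$.

The truncated equation has data $u_0(\chi(x))$ and $\psi(t,\chi(x))$, and coefficient
$$\hat\sigma(t,x,y)=g(t,\chi(x),[y]_R)\,\varphi(y).$$
It satisfies (B). Let $\hat\sigma_n^\pm$ be its envelopes and $v_n^\pm$ their solutions. Proposition 8 for (V), and Proposition 9 for (H), give $\Delta_n\to0$.

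Since $\varphi(y)\le\varphi([y]_R)$, we have $\hat\sigma\le\Lambda(1+|y|)$. The envelopes satisfy the same bound for $n\ge\Lambda$.

**The solution as a competitor.** Define the control
$$\rho_n(w,y)=\max\Big\{\hat\sigma_n^-(w,y),\ \min\big\{\sigma(w,u(w)),\,\hat\sigma_n^+(w,y)\big\}\Big\}.$$
It is $n$-Lipschitz in $y$ and lies between the envelopes. Let $u_n$ solve the truncated equation with this control. By (5),
$$\mathbb EF(u_n)-\mathbb EF(v_n^-)\to0. \tag{12}$$

By construction, $\rho_n(w,u(w))=\sigma(w,u(w))$ whenever $w\in[0,T]\times S_R$ and $|u(w)|\le R$. Let
$$\tau_R=\inf\Big\{t:\sup_{x\in S_R}|u(t,x)|\ge R\Big\}.$$
The supremum bounds of Section 2 give $\mathbb P(\tau_R\le T)\le C/R$.

On the circle and for (V), $u$ and $u_n$ solve the same Lipschitz equation up to $\tau_R$. By Gronwall's lemma, they agree up to that time.

On the line, let $u_n'$ be the solution with the original data whose control is $\rho_n$ over $S_R$ and $\rho_u$ elsewhere. For the same reason, $u_n'=u$ up to $\tau_R$. Lemma 4(ii) gives
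$$\mathbb E|u_n'(z_i)-u_n(z_i)|\le Ce^{-(R-|x_i|)^2/(4T)},$$
with $C$ independent of $n$ and $R$.

In every case, combining these facts with (12) yields
$$\limsup_n|\mathbb EF(u)-\mathbb EF(v_n^-)|\le\varepsilon(R),\qquad\text{where }\varepsilon(R)\to0\text{ as }R\to\infty.$$
The numbers $\mathbb EF(v_n^-)$ do not depend on the chosen solution $u$. So any two solutions have the same finite-dimensional distributions, and hence the same law.

### Adding the drift

We use Girsanov's theorem, checking the martingale property as in [ALP, Lemma 7.3] and [AD, Appendix B]. The bounds of Section 2 remain valid with an additional predictable drift bounded by $\Lambda(1+|u|)$.

Set $\beta=0$ wherever $\sigma=0$; this does not change $b$. Given a solution $u$ with drift $\psi+b$, let
$$Z=\mathcal E\Big(-\int\beta(w,u(w))\,W(dw)\Big).$$
Let $\zeta_k$ be the first time that $|u|$ reaches $k$ on a fixed compact set containing the spatial support of $\beta$. By Novikov's condition, $\mathbb Q_k=Z_{T\wedge\zeta_k}\mathbb P$ is a probability measure.

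Under $\mathbb Q_k$, the drift is $\psi+b\mathbf 1_{\{t>\zeta_k\}}$. The moment bounds therefore hold uniformly in $k$, and
$$\mathbb EZ_T\ge\mathbb Q_k(\zeta_k>T)\to1.$$
Thus $\mathbb Q=Z_T\mathbb P$ is a probability measure. Under it, $u$ solves (1) with the noise $\tilde W(dw)=W(dw)+\beta\,dw$. The required moment bound follows from $\mathbb E_{\mathbb Q}[u(z)^2;\zeta_k>T]\le\mathbb E_{\mathbb Q_k}u(z)^2\le C$. By the first part of the proof, the $\mathbb Q$-law of $u$ is uniquely determined.

The martingale measure $M=\sigma(\cdot,u)\tilde W$ is an adapted functional of $u$. For (H), it is recovered by applying $\partial_t-\frac12\partial_x^2$ to $u-m$. For (V), it is recovered by convolving $u-m$ with the resolvent of the first kind of $K$. With the convention $0/0=0$,
$$\frac{d\mathbb P}{d\mathbb Q}=\exp\Big(\int\frac\beta\sigma(w,u(w))\,M(dw)-\frac12\int\beta(w,u(w))^2\,dw\Big).$$
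The joint $\mathbb Q$-law of $u$ and this density is therefore determined by the $\mathbb Q$-law of $u$. This determines the $\mathbb P$-law of $u$ and completes the proof. ∎
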